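\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Kl}{\mathrm{Kl}_3}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sump}{\sideset{}{^+}\sum}

\begin{document}

\title[The second moment of twisted $\GL(3)$ $L$-functions]{Hyper-Kloosterman sums, horospheres and the second moment of twisted $\GL(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sixth moment of Dirichlet $L$-functions at the central point, averaged over the modulus, is known with a power saving, but the proof factors the ternary divisor function and does not apply to cusp forms. We prove the analogue for $\GL(3)$ cusp forms: an unconditional asymptotic formula with a power saving for the second moment of $L(1/2,F\times\chi)$, with no restriction on the moduli and no average over $t$. The proof rests on two estimates beyond the large sieve, one of them for sums of hyper-Kloosterman sums over the modulus. Both come from mixing on congruence quotients of $\SL_3(\R)$.
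\end{abstract}

\maketitle

\section{Introduction}

\subsection{Averages over the modulus}
Kuznetsov's formula detects cancellation when classical Kloosterman sums are summed over the modulus. For $L$-functions of degree three one would like the same for
$$\Kl(n;q)=\frac1q\sums_{x,y\bmod q}e\Big(\frac{x+y+n\overline{xy}}{q}\Big).$$
These sums occur in the Poincar\'e series of Bump, Friedberg and Goldfeld \cite{BFG}, and Buttcane \cite{Bu2} has expressed their averages spectrally, but we know of no power saving over Deligne's bound. In mean square over $n$, Weil's bound and the large sieve give
\begin{equation}\label{old}
\sum_{|n|\le N}\Big|\sum_qW\Big(\frac qQ\Big)\Kl(n;q)\Big|^2\ll (N+Q^2)Q^{1+\eps}.
\end{equation}
This is square-root cancellation for $N\ge Q^2$, and it says nothing for $N\le Q$. In applications the term $Q^3$ has been avoided by working with moduli that factor conveniently, as in \cite{Lu,RY,LLL}. We lower it for unrestricted moduli.

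Throughout, $W$ and $V$ are smooth functions supported in $[1,2]$.

\begin{theorem}\label{thm1}
There are absolute constants $C,\delta>0$ such that for $N,Q\ge1$ and $b,f\in\mathbb N$ we have
$$\sum_{|n|\le N}\Big|\sum_{\substack{f\mid q\\(q,b)=1}}W\Big(\frac qQ\Big)\Kl(n\bar b;q)\Big|^2\ll_{W,\eps}NQ^{1+\eps}+(bf)^CQ^{3-\delta}.$$
\end{theorem}

The second estimate concerns the Hecke eigenvalues $\lambda(m)$ of a Hecke--Maass cusp form $F$ for $\SL_3(\Z)$, summed to a length close to $Q^2$.

\begin{theorem}\label{thm2}
There are absolute constants $C,\delta>0$ with the following property. Let $M,Q\ge1$ and $Z^*=\max(M/Q^2,Q^2/M)$. Let $\omega:\Z^2\to\mathbb C$ be bounded by $1$ and periodic modulo $r$ in both variables, with $\omega(a+q,q)=\omega(a,q)$. Then
$$\sum_{|n|\le Q^{3/2}}\Big|\sum_qW\Big(\frac qQ\Big)\sums_{a\bmod q}\omega(a,q)\sum_m\frac{\lambda(m)}{\sqrt m}V\Big(\frac mM\Big)e\Big(\frac{a(m-n)}q\Big)\Big|^2\ll_{F,V,W}(rZ^*)^CQ^{4-\delta}.$$
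\end{theorem}

Here two applications of the large sieve give $Z^*Q^{4+\eps}$.

Both proofs begin with Poisson summation in $n$. This leaves correlations between fractions $a/q$ and $a'/q'$ for which $j=aq'-a'q$ is small. The large sieve amounts to bounding these correlations trivially, so any power saving in them suffices.

For Theorem \ref{thm1} they are essentially sums of $S(\bar jq',1;q)S(-\bar jq,1;q')$ over $q$ and $q'$. The point is that this product is a Kloosterman sum for the long Weyl element of $\SL_3$. Buttcane \cite{Bu1} proved cancellation in such sums at level one. We need a version with congruence conditions, and derive it from the decay of matrix coefficients.

For Theorem \ref{thm2} we realize the $m$-sums as Fourier coefficients of vectors in the representation generated by $F$. Parseval's identity then turns the correlation into an integral over an expanding horosphere, which equidistributes. Combining the Cauchy--Schwarz inequality with mixing in this way is in the spirit of Venkatesh \cite{Ve}.

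\subsection{The second moment}
Huxley \cite{Hu} bounded the sixth moment of Dirichlet $L$-functions of conductor up to $Q$ with the correct order of magnitude. Conrey, Iwaniec and Soundararajan \cite{CIS2} found an asymptotic formula after a short average over the critical line. A cuspidal counterpart of that formula is due to Conrey, Kwan, Lin and Turnage-Butterbaugh; see the account in \cite{ChL}. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} removed the extra average for Dirichlet $L$-functions. To handle the unbalanced sums that then appear, they open the ternary divisor function, a step with no analogue for cusp forms.

For a $\GL(3)$ cusp form at the central point, the first moment over all moduli was evaluated by Blomer and Li \cite{BL}. Li, Li and Lin \cite{LLL} treated the product with one Dirichlet $L$-function, for moduli having a small divisor. Theorems \ref{thm1} and \ref{thm2} give the second moment.

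Let $F_1,F_2$ be Hecke--Maass cusp forms for $\SL_3(\Z)$, possibly equal, with eigenvalues $\lambda_1,\lambda_2$. Put
$$\gamma_{ij}(s)=L_\infty(\tfrac12+s,F_i)L_\infty(\tfrac12+s,\widetilde F_j),\qquad D_{ij}(s;q)=\sum_{(n,q)=1}\frac{\lambda_i(n)\overline{\lambda_j(n)}}{n^s},$$
$$\mathcal M(q)=\frac1{\gamma_{12}(0)}\operatorname*{res}_{s=0}\frac{q^{3s}}s\Big(\gamma_{12}(s)D_{12}(1+2s;q)+\gamma_{21}(s)D_{21}(1+2s;q)\Big).$$
We write $\sum^+$ for a sum over the primitive even characters modulo $q$, and $\phi^+(q)$ for their number.

\begin{theorem}\label{thm3}
There is an absolute constant $\delta>0$ such that
$$\sum_qW\Big(\frac qQ\Big)\sump_{\chi\bmod q}L(\tfrac12,F_1\times\chi)\overline{L(\tfrac12,F_2\times\chi)}=\sum_qW\Big(\frac qQ\Big)\phi^+(q)\mathcal M(q)+O_{F_1,F_2,W}(Q^{2-\delta}).$$
\end{theorem}

This is the main term predicted by the recipe of \cite{CFKRS}. For $F_1=F_2$ the pole at $s=0$ is double, and the main term has size $Q^2\log Q$. The Ramanujan conjecture is not assumed. We have not computed $\delta$.

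The approximate functional equation produces sums of lengths $M\ge N$ with $MN\le Q^{3+\eps}$. Below $M=Q^2$ the asymptotic large sieve applies. Above $M=Q^2$ we dualize the long sum and use Theorem \ref{thm1}. Both arguments stop at $M=Q^2$, $N=Q$, and Theorem \ref{thm2} closes the gap.

\section{Preparation}

The letters $C$ and $\delta$ denote absolute positive constants, large and small respectively. Like $\eps$, they may change between occurrences. Implied constants may depend on $\eps$ and on the cusp forms. Their dependence on a smooth weight is always polynomial in the supremum norms of finitely many derivatives. We assume that $Q$ is large.

\subsection{Farey fractions}
Fix an even Schwartz function $\kappa\ge0$ with $\kappa\ge1$ on $[-1,1]$ and $\hat\kappa$ supported in $[-1,1]$. Let $H\ge1$, and let $\Psi$ be a function on $\mathbb Q/\Z$ supported on reduced fractions $a/q$ with $Q\le q\le2Q$. Define
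$$\mathcal C_j=\sum_{aq'-a'q=j}\Psi\Big(\frac aq\Big)\overline{\Psi\Big(\frac{a'}{q'}\Big)}\hat\kappa\Big(\frac{Hj}{qq'}\Big),$$
where pairs of reduced fractions are taken modulo simultaneous translation by integers.

\begin{lemma}\label{farey}
We have $\mathcal C_j\ll\|\Psi\|_2^2$ and
$$\sum_{|n|\le H}\Big|\sum_\xi\Psi(\xi)e(n\xi)\Big|^2\le H\sum_{|j|\le4Q^2/H}|\mathcal C_j|.$$
\end{lemma}

\begin{proof}
Given $a/q$ and $j$, we have $q'\equiv j\bar a\pmod q$. So each fraction has at most two partners on either side, which proves the first bound. For the second, insert $\kappa(n/H)$, open the square and apply Poisson summation.
\end{proof}

\subsection{Mixing}
Let $G=\SL_3(\R)$, let $U$ be the upper triangular unipotent subgroup, and let $\Gamma(\ell)$ be the principal congruence subgroup. We write $U(\ell)=U\cap\Gamma(\ell)$ and $R$ for right translation. All quotients $\Gamma(\ell)\backslash G$ carry the measure induced by one fixed Haar measure. Let $\|\Phi\|_k$ be the largest supremum norm of the right derivatives of $\Phi$ of order at most $k$.

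For real $f\in C_c^\infty(G)$ and a non-degenerate character $\psi$ of $U(\ell)\backslash U$, put
$$P_{f,\psi}(g)=\sum_{\gamma\in U(\ell)\backslash\Gamma(\ell)}\int_Uf(u\gamma g)\bar\psi(u)\,du.$$
This is a smooth compactly supported function on $\Gamma(\ell)\backslash G$. Unfolding gives
\begin{equation}\label{unfold}
\langle\Phi,P_{f,\psi}\rangle=\int_Gf(p)\int_{U(\ell)\backslash U}\Phi(vp)\bar\psi(v)\,dv\,dp.
\end{equation}

\begin{lemma}\label{decay}
Let $a=\diag(a_1,a_2,a_3)\in G$ with $0<a_1\le a_2\le a_3$, and let $\Phi_1,\Phi_2$ be smooth functions on $\Gamma(\ell)\backslash G$ with bounded derivatives. For an absolute constant $k$ we have
$$\langle R(a)\Phi_1,\Phi_2\rangle\ll\ell^C(a_1/a_3)^{1-\theta-\eps}\|\Phi_1\|_k\|\Phi_2\|_k,$$
with $\theta=1/2$ if $\Phi_2$ has mean zero, and with $\theta=2/5$ if $\Phi_2=P_{f,\psi}$.
\end{lemma}

\begin{proof}
By Langlands' spectral decomposition \cite{MW}, the space $L^2(\Gamma(\ell)\backslash G)$ consists of
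\begin{itemize}
\item[(i)] the constants;
\item[(ii)] Eisenstein series induced from characters of a maximal parabolic;
\item[(iii)] cusp forms, and Eisenstein series induced from the Borel subgroup or from cusp forms on $\GL(2)\times\GL(1)$.
\end{itemize}
Each irreducible representation $\pi$ in (ii) or (iii) is tempered, or is a subquotient of a principal series whose parameter has real part $(\sigma,0,-\sigma)$. In (ii) we have $\sigma=1/2$. In (iii) we have $0\le\sigma\le2/5$, by the bound $1/2-1/(n^2+1)$ of Luo, Rudnick and Sarnak \cite{LRS} for cusp forms on $\GL(n)$, extended to ramified places in \cite[Section 3]{MS}. The forms in (i) and (ii) have no non-degenerate Fourier coefficients, so by \eqref{unfold} they are orthogonal to $P_{f,\psi}$. In both cases we may therefore assume $\sigma\le\theta$.

Let $\Xi_\sigma$ be the spherical function with parameter $(\sigma,0,-\sigma)$. It is even and log-convex in $\sigma$, it is invariant under $g\mapsto g^{-1}$, and $\Xi_1=1$. Hence $\Xi_\sigma\le\Xi_\theta\le\Xi_0^{1-\theta}$, and Harish-Chandra's estimate gives $\Xi_0(a)\ll(a_1/a_3)^{1-\eps}$. The integral formula for matrix coefficients of a principal series shows that $\langle\pi(g)v,v\rangle\ll_v\Xi_\theta(g)$ for $\mathrm{SO}(3)$-finite $v$. The same holds for tempered $\pi$.

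We make this uniform by an argument from \cite{CHH}. Let $h\in C_c(G)$ and $|h|\le h^\sharp$, where $h^\sharp\in C_c(G)$ is bi-$\mathrm{SO}(3)$-invariant. Integration against $\Xi_\theta$ is multiplicative on bi-invariant functions, so
$$\langle\pi(h^**h)^nv,v\rangle\ll_v\Big(\int h^\sharp\,\Xi_\theta\Big)^{2n}\qquad(n\ge1).$$
As the vectors $v$ are dense, the spectral theorem gives $\|\pi(h)\|\le\int h^\sharp\Xi_\theta$. In particular, $\|\pi(h')^*\pi(a)\pi(h)\|\ll\Xi_\theta(a)$ for fixed $h,h'\in C_c(G)$, uniformly in $\pi$.

Finally, a parametrix for a high power $\mathcal D$ of a left-invariant Laplacian provides fixed $h_1,h_2\in C_c(G)$ with $\Phi=R(h_1)\Phi+R(h_2)\mathcal D\Phi$ for all smooth $\Phi$. We insert this for $\Phi_1$ and $\Phi_2$, and use that $\Gamma(\ell)\backslash G$ has volume $O(\ell^8)$.
\end{proof}

For $x\in\R^2$ let $u(x)=\left(\begin{smallmatrix}I_2&x\\0&1\end{smallmatrix}\right)$, and put $g_M=\diag(M^{-1/6},M^{-1/6},M^{1/3})$. The next lemma is an instance of Margulis' thickening argument, cf.\ \cite{KM}.

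\begin{lemma}\label{horo}
Let $\Phi$ be smooth on $\Gamma(\ell)\backslash G$ with bounded derivatives, and let $M\ge1$. Then
$$\frac1{\ell^2}\int_{[0,\ell]^2}\Phi(u(x)g_M)\,dx=\operatorname{mean}(\Phi)+O(\ell^CM^{-\delta}\|\Phi\|_k).$$
\end{lemma}

\begin{proof}
Let $P^-$ be the parabolic subgroup opposite to $u(\R^2)$. In the coordinates $u(x)p$, Haar measure is $dx\,dp$ with $dp$ a right Haar measure on $P^-$. Fix $\eta\in C_c^\infty(\R^2)$ whose integer translates sum to $1$. Let $\Omega\ge0$ be a bump function of mass $1$ on $P^-$, supported within $\Delta$ of the identity.

Let $\Theta$ be the sum over $\Gamma(\ell)$ of the function $u(x)p\mapsto\ell^{-2}\eta(x/\ell)\Omega(p)$. Then $\int\Theta=1$ and $\|\Theta\|_k\ll(\ell/\Delta)^C$. The map $p\mapsto g_M^{-1}pg_M$ does not expand, so $\langle R(g_M)\Phi,\Theta\rangle$ differs from the left side of the lemma by $O(\Delta\|\Phi\|_1)$. By Lemma \ref{decay} it differs from $\operatorname{mean}(\Phi)$ by $O((\ell/\Delta)^CM^{-1/5}\|\Phi\|_k)$. Take $\Delta$ to be a small negative power of $M$.
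\end{proof}

\subsection{Kloosterman sums for the long element}
For $g\in G$ put $c_1(g)=g_{31}$ and $c_2(g)=g_{21}g_{32}-g_{22}g_{31}$. If both are non-zero, then $g=u\,t(c_1,c_2)\,v$ with unique $u,v\in U$, where
$$t(c_1,c_2)=\begin{pmatrix}0&0&1/c_2\\0&-c_2/c_1&0\\c_1&0&0\end{pmatrix}.$$
For $g\in\SL_3(\Z)$ the entries of $u$ and $v$ lie in $\Z[1/(c_1c_2)]$, and $c_1v_{12},\,c_2v_{23}\in\Z$. For $c_1,c_2\in\mathbb N$ and $n_1,n_2\in\Z$ define
$$K(n_1,n_2;c_1,c_2)=\sum_{\gamma=u\,t(c_1,c_2)\,v}e(u_{12}+u_{23}+n_1v_{12}+n_2v_{23}),$$
with $\gamma$ running over $U(1)\backslash\SL_3(\Z)/U(1)$. We need two known facts. By \cite[Section 4]{BFG}, or from the explicit formula in \cite[Section 2]{BBM},
\begin{equation}\label{factor}
K(n_1,n_2;c_1,c_2)=S(n_1c_2,1;c_1)S(n_2c_1,1;c_2)\qquad\text{if }(c_1,c_2)=1.
\end{equation}
Stevens' bound \cite[Theorem 5.1]{St}, in the uniform form recorded in \cite{Bu1}, gives
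\begin{equation}\label{stevens}
K(n_1,n_2;c_1,c_2)\ll(c_1c_2)^{1/2+\eps}(c_1,c_2)^{1/2}\qquad\text{if }(n_1n_2,c_1c_2)=1.
\end{equation}

\subsection{The Kirillov model}\label{kir}
Let $\pi$ be the space of smooth vectors in the representation of $G$ generated by $F$. Its elements are functions on $\SL_3(\Z)\backslash G=\GL_3(\Z)\R^\times\backslash\GL_3(\R)$ with bounded derivatives. We embed $\GL_2$ in the upper left corner and write $U_2$ for its upper unipotent subgroup. Let $\mathcal W_\varphi$ be the restriction to $\GL_2(\R)$ of the Whittaker function of $\varphi\in\pi$.

The Fourier expansion \cite[Chapter 6]{Go} reads
\begin{equation}\label{fourier}
\varphi(u(x)h)=\sum_{\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)}\sum_{k\ge1}e\big(k(qx_1+dx_2)\big)\sum_{m\ne0}\frac{A(k,|m|)}{k|m|}\mathcal W_\varphi\big(\diag(km,k)\gamma h\big)
\end{equation}
for $h\in\GL_2(\R)$. Here $\gamma\in U_2(\Z)\backslash\SL_2(\Z)$ and $A(1,m)=\lambda(m)$. The operator $R(u(x))$ multiplies $\mathcal W_\varphi(g)$ by $e(g_{21}x_1+g_{22}x_2)$.

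By \cite[Section 3]{JS} and \cite{Ba}, the Petersson inner product is a constant multiple of
\begin{equation}\label{inner}
\int_{U_2(\R)\backslash\GL_2(\R)}\mathcal W_{\varphi_1}(g)\overline{\mathcal W_{\varphi_2}(g)}\,dg.
\end{equation}
By \cite[Proposition 5]{Ja}, every smooth function $\mathcal W$ on $\GL_2(\R)$ that is compactly supported modulo $U_2(\R)$ and satisfies $\mathcal W(\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)g)=e(y)\mathcal W(g)$ equals $\mathcal W_\varphi$ for a unique $\varphi\in\pi$. For fixed support, the closed graph theorem bounds $\|\varphi\|_k$ in terms of finitely many derivatives of $\mathcal W$.

\subsection{Bounds for coefficients and $L$-functions}
The Satake parameters of our forms are at most $p^{2/5}$ in modulus, and their archimedean parameters have real part at most $2/5$ in modulus \cite{LRS}. The Rankin--Selberg bound and the Hecke relations give
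\begin{equation}\label{RS}
\sum_{k\le X}\sum_{m\le Y}|A(k,m)|^2\ll(XY)^{1+\eps}.
\end{equation}
So $\rho(g)=\sum_{h\mid g}(|\lambda_1(h)|+|\lambda_2(h)|)$ satisfies $\sum_{g\le X}\rho(g)^2\ll X^{1+\eps}$.

For a character $\psi$ modulo $k$ induced by the primitive character $\psi^*$, and for $T\ge1$, put
$$\mathcal L(\psi,T)=\frac1T\sum_{i=1}^2\int_\R|L(\tfrac12+it,F_i\times\psi^*)|^2\Big(1+\frac{|t|}T\Big)^{-4}dt.$$

\begin{lemma}\label{Lfun}
The series $\sum_m\lambda_i(gm)\psi(m)m^{-s}$ is entire, and for $\Re s\ge1/2$ it is $\ll(gk)^\eps\rho(g)|L(s,F_i\times\psi^*)|$. Moreover, for $X\ge1$,
\begin{equation}\label{mean}
\sum_{k\le X}\sum_{\psi\bmod k}\mathcal L(\psi,T)\ll(XT)^\eps X^2T^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_i$, with $\lambda(p^\nu)=0$ for $\nu<0$. The Hecke recursion shows that $\sum_{n\ge0}\lambda(p^{\nu+n})x^n$ is the Euler factor at $p$ times
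$$\lambda(p^\nu)+\big(\lambda(p^{\nu-2})-\overline{\lambda(p)}\lambda(p^{\nu-1})\big)x+\lambda(p^{\nu-1})x^2.$$
For $|x|\le p^{-1/2}$, both $\lambda(p)x$ and the inverse Euler factor are bounded. This proves the first claim.

The approximate functional equation, the hybrid large sieve \cite[Theorems 5.3 and 7.17]{IK} and \eqref{RS} bound the mean square over primitive characters of conductor at most $X$ and $|t|\le T$ by $(XT)^\eps(X^2T+(XT)^{3/2})$. This implies \eqref{mean}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Sums of long element Kloosterman sums}
Rational arguments of a Kloosterman sum are read modulo its modulus.

\begin{lemma}\label{long}
Let $r\in\mathbb N$ and $Q/r\le X_1,X_2\le Q$. Let $\nu_1,\nu_2$ be rational numbers whose numerators and denominators divide $r$. Let $z_1,z_2$ be units modulo $r$, and let $w$ be smooth and supported in $[1,2]^2$. Then
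$$\sum_{\substack{c_i\equiv z_i\ (r)\\(c_1,c_2)=1}}S(\nu_1c_2,1;c_1)S(\nu_2c_1,1;c_2)\,w\Big(\frac{c_1}{X_1},\frac{c_2}{X_2}\Big)\ll r^CQ^{3-\delta}.$$
\end{lemma}

\begin{proof}
By Weil's bound we may assume $r\le Q^{1/10}$. For $c_i\equiv z_i\pmod r$ write $K(c)=K(\nu_1,\nu_2;c_1,c_2)$, with $\nu_i$ replaced by integers congruent to them modulo $c_1c_2$. By \eqref{factor} our sum is $\sum_{(d,r)=1}\mu(d)\mathcal K_d$, where
$$\mathcal K_d=\sum_{\substack{c_i\equiv z_i\ (r)\\d\mid(c_1,c_2)}}K(c)\,w\Big(\frac{c_1}{X_1},\frac{c_2}{X_2}\Big).$$
From \eqref{stevens} we obtain
\begin{equation}\label{trivK}
\sum_{\substack{c_i\le3Q,\ c_i\equiv z_i\ (r)\\d\mid(c_1,c_2)}}|K(c)|\ll Q^{3+\eps}d^{-3/2}.
\end{equation}
So the terms $d>D$ contribute $O(Q^{3+\eps}D^{-1/2})$.

Let $d\le D$ and $\ell=rd$. Let $\mathcal X$ be the set of $\gamma\in\SL_3(\Z)$ with $\gamma\equiv t(z_1,z_2)\pmod r$ and $d\mid(c_1(\gamma),c_2(\gamma))$. It is stable under $U(r)$ and $\Gamma(\ell)$ on both sides. The characters
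$$\psi_1(u)=e(u_{12}+u_{23}),\qquad\psi_2(v)=e(\nu_1v_{12}+\nu_2v_{23})$$
are trivial on $U(r)$. For $c=(c_1,c_2)$ occurring in $\mathcal K_d$ we claim that
\begin{equation}\label{cosets}
K(c)=\sum_{\gamma=u\,t(c)\,v\,\in\,U(r)\backslash\mathcal X/U(r)}\psi_1(u)\psi_2(v).
\end{equation}
Indeed, $u$ and $v$ can be reduced modulo $r$, and $\gamma\equiv t(c)$ holds if and only if $u\equiv v\equiv1\pmod r$. So each $U(1)$-double coset contains exactly one $U(r)$-double coset from $\mathcal X$. For its elements $v_{12}\in rc_1^{-1}\Z$ and $v_{23}\in rc_2^{-1}\Z$, so replacing $\nu_i$ by the integers above does not change $\psi_2(v)$.

Fix $\eta\in C_c^\infty(U)$ of mass $1$. Put $f_1(u\,t(y)\,v)=\psi_1(u)w(y)\eta(v)$, extended by zero to $G$. Let $f_2\ge0$ be a bump function of mass $1$ supported within $\Delta$ of the identity, where $\Delta\ge1/Q$ is small. Define
$$P_1(g)=\sum_{\gamma\in U(r)\backslash\mathcal X}f_1(\gamma g),\qquad P_2=P_{f_2,\psi_2},\qquad a=\diag\Big(\frac1{X_1},\frac{X_1}{X_2},X_2\Big).$$
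Both $P_i$ are functions on $\Gamma(\ell)\backslash G$. Their summands are supported in a fixed compact set modulo $U(1)$, so $\|P_i\|_k\ll(\ell/\Delta)^C$. Lemma \ref{decay} gives
\begin{equation}\label{spec}
\langle R(a)P_1,P_2\rangle\ll(\ell/\Delta)^C(X_1X_2)^{-3/5+\eps}.
\end{equation}

We now evaluate the left side by \eqref{unfold}. Write $p$ in the support of $f_2$ as $v_pb$, with $v_p\in U$ and $b$ lower triangular. Then $v_p$ and $b'=a^{-1}ba$ are $1+O(\Delta)$. Since $\gamma vpa=\gamma vv_pa\,b'$ and $c_i(\gamma vv_pa)=c_i(\gamma)/X_i$, only matrices with $X_i/2\le c_i(\gamma)\le3X_i$ contribute. The group $U(r)$ acts freely on their cosets, so \eqref{cosets} gives
$$\langle R(a)P_1,P_2\rangle=d^3\sum_cK(c)\int_Gf_2(p)\int_Uf_1(t(c)vv_pab')\bar\psi_2(v)\,dv\,dp.$$

Substitute $vv_p=av'a^{-1}$. The Jacobian is $(X_1X_2)^{-2}$, we have $t(c)a=t(c_1/X_1,c_2/X_2)$, and $v'$ lies in a fixed compact set. Conjugation by $a$ multiplies $v'_{12}$ and $v'_{23}$ by at most $r^2/Q$, so $\psi_2(v)=1+O(r^3\Delta)$. Removing $b'$ changes $f_1$ by $O(\Delta)$. The double integral is therefore
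$$(X_1X_2)^{-2}\big(w(c_1/X_1,c_2/X_2)+O(r^3\Delta)\big).$$
Together with \eqref{trivK} and \eqref{spec}, this shows that
$$\mathcal K_d\ll(rD/\Delta)^CQ^{14/5+\eps}+r^3\Delta Q^{3+\eps}.$$
We take $\Delta=D^{-2}$, let $D$ be a small power of $Q$, and sum over $d\le D$.
\end{proof}

\subsection{Completion of the proof}
We have
$$\Kl(n\bar b;q)=\frac1q\sums_{a\bmod q}S(\overline{ab},1;q)e\Big(\frac{an}q\Big).$$
So we apply Lemma \ref{farey} with
$$\Psi(a/q)=\mathbf 1_{f\mid q,\ (q,b)=1}\,W(q/Q)\,q^{-1}S(\overline{ab},1;q),\qquad H=\max(N,Q^2/J),$$
where $1\le J\le Q$. Weil's bound gives $\Psi\ll Q^{-1/2+\eps}$ and $\mathcal C_0\ll Q^{1+\eps}$. By the large sieve we may assume $bf\le Q$. It suffices to prove
\begin{equation}\label{Cj1}
\mathcal C_j\ll(bf|j|)^CQ^{1-\delta}\qquad(0<|j|\le4Q^2/H).
\end{equation}
Indeed, the mean square is then $\ll NQ^{1+\eps}+Q^{3+\eps}/J+(bfJ)^CQ^{3-\delta}$, and we let $J$ be a small power of $Q$.

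In $\mathcal C_j$ write $q=q_0c_1$ and $q'=q_0'c_2$, where all prime factors of $q_0q_0'$ divide $jf$ and $(c_1c_2,jf)=1$. Since $(q,q')\mid j$, we have $(c_1,c_2)=1$. There are $O(Q^{1+\eps}/D)$ moduli $q\le2Q$ with $q_0>D$, and each fraction has at most two partners. So the terms with $\max(q_0,q_0')>D$ contribute $O(Q^{1+\eps}/D)$.

Fix $q_0,q_0'\le D$. We are summing over $a\bmod q$ and $a'\bmod q'$ with $aq'-a'q\equiv j\pmod{qq'}$. This forces $\bar a\equiv\bar jq_0'c_2\pmod{c_1}$ and $\overline{a'}\equiv-\bar jq_0c_1\pmod{c_2}$. By the Chinese remainder theorem, the sum of $S(\overline{ab},1;q)S(\overline{a'b},1;q')$ over $a,a'$ equals
$$S(\nu_1c_2,1;c_1)S(\nu_2c_1,1;c_2),\qquad\nu_1=\frac{q_0'}{jbq_0^2},\quad\nu_2=-\frac{q_0}{jbq_0'^2},$$
times a factor of size at most $(q_0q_0')^2$ that depends only on $c_1,c_2$ modulo $q_0q_0'$.

Put $r=|j|bf(q_0q_0')^2$. The remaining conditions on $c_1,c_2$ say that they are coprime to $r$ and to each other. The smooth weight is $Q^{-2}w(q/Q,q'/Q)$, where
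$$w(x,y)=\frac{W(x)\overline{W(y)}}{xy}\hat\kappa\Big(\frac{Hj}{Q^2xy}\Big)$$
has bounded derivatives. Splitting into residue classes modulo $r$ and applying Lemma \ref{long} with $X_1=Q/q_0$ and $X_2=Q/q_0'$, we find
$$\mathcal C_j\ll Q^{1+\eps}/D+(bf|j|D)^CQ^{1-\delta}.$$
Taking for $D$ a small power of $Q$ proves \eqref{Cj1}. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{Neighbouring fractions}
By the large sieve we may assume $r,Z^*\le Q^{1/100}$. Put $Z=M/Q^2$ and
$$S(\xi)=\sum_m\frac{\lambda(m)}{\sqrt m}V\Big(\frac mM\Big)e(m\xi),\qquad\Psi(a/q)=W(q/Q)\,\omega(a,q)\,S(a/q).$$
The large sieve and \eqref{RS} give $\|\Psi\|_2^2\ll Z^*Q^{2+\eps}$. We apply Lemma \ref{farey} with $H=Q^2/J$, where $1\le J\le Q^{1/10}$, and bound $\mathcal C_j$ trivially for the $O(Z^*Q^\eps)$ values of $j$ with $|j|Z<Q^\eps$. It suffices to prove
\begin{equation}\label{Cj2}
\mathcal C_j\ll(rJZ^*)^CQ^{2-\delta}\qquad(Q^\eps/Z\le|j|\le4J).
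\end{equation}
The mean square is then $\ll(Z^*)^2Q^{4+\eps}/J+(rJZ^*)^CQ^{4-\delta}$, and we let $J$ be a small power of $Q$.

The pairs with $aq'-a'q=j$ are parametrized bijectively by
$$\gamma=\begin{pmatrix}a&b\\q&d\end{pmatrix}\in U_2(\Z)\backslash\SL_2(\Z),\qquad\begin{pmatrix}a'\\q'\end{pmatrix}=\gamma\begin{pmatrix}t\\j\end{pmatrix},\qquad0\le t<|j|,\quad(t,j)=1,$$
with the weights enforcing $q,q'>0$. Fix $t$. The product $\omega(a,q)\overline{\omega(a',q')}$ is a function on $U_2(\Z/r\Z)\backslash\SL_2(\Z/r\Z)$. It therefore equals $\Omega(q,d)$ for an $r$-periodic function $\Omega$ on $\Z^2$ bounded by $1$. The contribution of $t$ to $\mathcal C_j$ is
$$\mathcal C_{j,t}=\sum_{(q,d)=1}\Omega(q,d)\,w\Big(\frac qQ,\frac{q'}Q\Big)S\Big(\frac aq\Big)\overline{S\Big(\frac{a'}{q'}\Big)},$$
where now $w(x,y)=W(x)\overline{W(y)}\hat\kappa(Hj/(Q^2xy))$.

\subsection{Choice of vectors}
Put $\Lambda=jZ$, so that $|\Lambda|\ge Q^\eps$, and let $V_0(y)=y^{1/2}V(y)$. Fix $w_0\in C_c^\infty(\R_{>0}\times\R)$ equal to $1$ on $[1,2]\times[-2,2]$. By Section \ref{kir} there is $\varphi_0\in\pi$ with $\|\varphi_0\|_k\ll1$ and
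$$\mathcal W_{\varphi_0}(g)=e(g_{11}/g_{21})V_0(\det g)w_0(g_{21},g_{22}).$$
Let $\hat w_\Lambda$ be the Fourier transform of $w(y_1,\Lambda y_2)$, and define
$$\varphi_1=\int_{\R^2}\hat w_\Lambda(x)R(u(x))\varphi_0\,dx,\qquad\varphi_2=R\begin{pmatrix}0&-1/\Lambda\\\Lambda&0\end{pmatrix}\varphi_0.$$
Then $\|\varphi_i\|_k\ll|\Lambda|^C$ and
\begin{align*}
\mathcal W_{\varphi_1}(g)&=e(g_{11}/g_{21})V_0(\det g)\,w(g_{21},\Lambda g_{22}),\\
\mathcal W_{\varphi_2}(g)&=e(g_{12}/g_{22})V_0(\det g)\,w_0(\Lambda g_{22},-g_{21}/\Lambda).
\end{align*}
The factor $w_0$ in the second line is $1$ on the support of the first.

In terms of $\tau=\det g$ and the bottom row $(y_1,y_2)$, the measure in \eqref{inner} is $\tau^{-2}d\tau\,dy_1dy_2$. So $\langle\varphi_1,\varphi_2\rangle$ is a constant multiple of
$$\int_{\R^3}e\Big(\frac\tau{y_1y_2}\Big)|V_0(\tau)|^2w(y_1,\Lambda y_2)\frac{d\tau}{\tau^2}\,dy_1\,dy_2.$$
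On the support we have $|y_1y_2|^{-1}\asymp|\Lambda|$. Integration by parts in $\tau$ gives
\begin{equation}\label{orth}
\langle\varphi_1,\varphi_2\rangle\ll_BQ^{-B}\qquad\text{for every }B>0.
\end{equation}

Now put
$$h=\begin{pmatrix}1&t/j\\0&1\end{pmatrix}\begin{pmatrix}1/Q&0\\0&Q/M\end{pmatrix},\qquad\text{so that}\qquad\gamma h=\frac1Q\begin{pmatrix}a&a'/\Lambda\\q&q'/\Lambda\end{pmatrix}.$$
Let $\hat\varphi_i(v)$, for $v\in\Z^2$, be the Fourier coefficients of $x\mapsto\varphi_i(u(x)h)$. For $v=k(q,d)$ with $(q,d)=1$, formula \eqref{fourier} gives
$$\hat\varphi_1(v)\overline{\hat\varphi_2(v)}=w\Big(\frac{kq}Q,\frac{kq'}Q\Big)S_k\Big(\frac aq\Big)\overline{S_k\Big(\frac{a'}{q'}\Big)},$$
where
$$S_k(\xi)=\sum_{m\ge1}\frac{A(k,m)}{km}V_0\Big(\frac{k^2m}M\Big)e(m\xi).$$
As $S_1=M^{-1/2}S$, we obtain
\begin{equation}\label{prim}
\mathcal C_{j,t}=M\sum_{v\text{ primitive}}\Omega(v)\hat\varphi_1(v)\overline{\hat\varphi_2(v)}.
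\end{equation}

\subsection{Equidistribution}
In \eqref{prim} we replace the condition of primitivity by $\sum_{f\mid v,\,f\le D}\mu(f)$. This alters only the terms with $k>D$, each by a factor $O(Q^\eps)$. For given $k$ the denominators lie in $[Q/k,2Q/k]$, and each fraction has at most two partners. By the large sieve and \eqref{RS}, the error in $\mathcal C_{j,t}/M$ is
$$\ll Q^\eps\sum_{k>D}\frac{Q^2+M}{k^2}\sum_{m\le2M/k^2}\frac{k^2|A(k,m)|^2}{M^2}\ll\frac{Z^*Q^\eps}D.$$

For $f\le D$, the function $\Omega(v)\mathbf 1_{f\mid v}$ is a combination of $(rf)^2$ characters $e(v\cdot x_0)$, with $x_0\in(rf)^{-1}\Z^2$ and coefficients bounded by $1$. Modulo the centre we have $h=g_Mh_0$, where $h_0=\left(\begin{smallmatrix}1&t/j\\0&1\end{smallmatrix}\right)\diag(Z^{1/2},Z^{-1/2})$. By Parseval's identity,
$$\sum_ve(v\cdot x_0)\hat\varphi_1(v)\overline{\hat\varphi_2(v)}=\int_{[0,1]^2}\Phi(u(x)g_M)\,dx,\qquad\Phi(g)=\varphi_1(u(x_0)gh_0)\overline{\varphi_2(gh_0)}.$$
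The function $\Phi$ is left invariant under $\Gamma((rf)^2)$, and $\|\Phi\|_k\ll(JZ^*)^C$.

The mean of $\varphi(u(x_0)g)\overline{\varphi'(g)}$ is a $G$-invariant sesquilinear form in $\varphi,\varphi'\in\pi$. By the Cauchy--Schwarz inequality it is bounded, uniformly in $x_0$. Schur's lemma gives $\operatorname{mean}(\Phi)\ll|\langle\varphi_1,\varphi_2\rangle|$, which is negligible by \eqref{orth}. Lemma \ref{horo} now shows that
$$\mathcal C_{j,t}\ll M\big((rDJZ^*)^CM^{-\delta}+Z^*Q^\eps/D\big).$$
We let $D$ be a small power of $Q$ and sum over $t$. This proves \eqref{Cj2}. \qed

\section{Proof of Theorem \ref{thm3}}

\subsection{Initial reductions}
For primitive even $\chi$, the product of the two $L$-functions has root number $1$. Hence
$$\gamma_{12}(0)L(\tfrac12,F_1\times\chi)\overline{L(\tfrac12,F_2\times\chi)}=I_{12}+I_{21},$$
where
\begin{equation}\label{afe}
I_{ij}=\sum_{m,n}\frac{\lambda_i(m)\overline{\lambda_j(n)}\chi(m)\bar\chi(n)}{\sqrt{mn}}\int_{(\eps)}\gamma_{ij}(s)\Big(\frac{q^3}{mn}\Big)^s\frac{ds}{2\pi is}.
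\end{equation}
We apply smooth partitions of unity in $m$ and $n$. The pieces with $MN>Q^{3+\eps}$ are negligible. In the others we absorb the powers $q^{3s}$, $m^{-s}$, $n^{-s}$ into the weights, which is harmless since $\gamma_{ij}$ decays exponentially.

We are left with sequences
$$a_m=\frac{\lambda_1(m)}{\sqrt m}V_1\Big(\frac mM\Big),\qquad b_n=\frac{\lambda_2(n)}{\sqrt n}V_2\Big(\frac nN\Big),$$
where $V_1,V_2$ are supported in $[1,2]$, and with the sums
$$\mathcal S=\sum_qW\Big(\frac qQ\Big)\sump_{\chi\bmod q}\sum_{m,n}a_m\bar b_n\chi(m)\bar\chi(n).$$
Let $\mathcal S_0$ be the contribution of $m=n$. We shall prove
\begin{equation}\label{goal}
\mathcal S-\mathcal S_0\ll Q^{2-\delta}.
\end{equation}
By symmetry we may assume $M\ge N$. Note that $\|a\|_2,\|b\|_2\ll Q^\eps$.

For $(x,q)=1$ we have
\begin{equation}\label{mob}
\sump_{\chi\bmod q}\chi(x)=\sum_{dr=q}\mu(d)\sum_{\substack{\psi\bmod r\\\text{even}}}\psi(x)=\frac12\sum_\pm\sum_{\substack{dr=q\\x\equiv\pm1\ (r)}}\mu(d)\phi(r).
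\end{equation}
By Lemma \ref{Lfun} and Mellin inversion, for $g$ and the modulus of $\psi$ at most $Q^C$,
\begin{equation}\label{poly}
\Big|\sum_ma_{gm}\psi(m)\Big|^2+\Big|\sum_nb_{gn}\psi(n)\Big|^2\ll Q^\eps\frac{\rho(g)^2}g\mathcal L(\psi,1).
\end{equation}
We distinguish three ranges in terms of a small absolute constant $\eta>0$, to be fixed in Section \ref{middle}. In the last two ranges $M>2N$, so $\mathcal S_0=0$.

\subsection{The range $M\le Q^{2-\eta}$}
Here we switch to the complementary divisor, following Conrey, Iwaniec and Soundararajan \cite{CIS1,CIS2}. Let $D\le Q/3$ and insert \eqref{mob}. By \eqref{poly} and \eqref{mean}, the terms $d>D$ contribute $\ll Q^\eps\sum_{d>D}(Q/d)^2\ll Q^{2+\eps}/D$ to $\mathcal S$. The same bound holds trivially for $\mathcal S_0$.

For $d\le D$ we have $r\ge3$, so $r\mid2m$ and $(r,m)=1$ are incompatible. It remains to bound
$$\mathcal R=\sum_{\substack{(mn,d)=1\\m\pm n\ne0}}a_m\bar b_n\sum_{\substack{r\mid m\pm n\\(r,m,n)=1}}\phi(r)W\Big(\frac{dr}Q\Big).$$
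We use
$$\phi(r)\mathbf 1_{(r,m,n)=1}=r\sum_{f_1\mid r}\frac{\mu(f_1)}{f_1}\sum_{f_2\mid(r,m,n)}\mu(f_2)$$
and write $|m\pm n|=rh$. Then $f_1,f_2\le2Q$ and $h\le4dM/Q$, and the conditions become $f_2\mid(m,n)$ and $[f_1,f_2]h\mid m\pm n$.

Put $g=([f_1,f_2]h,m)$ and $k=[f_1,f_2]h/g$. The conditions now say that $f_2\mid g\mid(m,n)$, that $m/g$ and $n/g$ are coprime to $k$, and that $m/g\equiv\mp n/g\pmod k$. We detect the last two by characters $\psi$ modulo $k$.

With $W_1(x)=xW(x)$ and $T_h=dM/(hQ)\ge1/4$, the smooth weight is $(Q/d)\,\mathcal V(m/M,n/M)$, where
$$\mathcal V(x,y)=W_1(T_h|x\pm y|)V_1(x)V_2(yM/N).$$
It vanishes when $m\pm n=0$. Put $T=1+T_h$. In the coordinates $\log x$ and $\log(y/x)$, the support of $\mathcal V$ has measure $O(1/T)$. Each derivative costs $O(1)$ in the first coordinate and $O(T)$ in the second. So the double Mellin transform satisfies
$$\widetilde{\mathcal V}(it_1,it_2)\ll T^{-1}(1+|t_1+t_2|)^{-10}(1+|t_2|/T)^{-10}.$$
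We separate $m$ and $n$ by Mellin inversion and apply Lemma \ref{Lfun}, viewing $\psi$ as a character modulo $kd$. This gives
$$\mathcal R\ll\frac{Q^{1+\eps}}d\sum_{f_1,f_2,h}\frac1{f_1}\sum_{\substack{gk=[f_1,f_2]h\\f_2\mid g}}\frac{\rho(g)^2}g\frac1{\phi(k)}\sum_{\psi\bmod k}\mathcal L(\psi,1+T_h).$$

Consider dyadic ranges $h\asymp H$ and $f_1/(f_1,f_2)\asymp E$. Then $f_1\gg E$ and $k\ll EH$, and each pair $(g,k)$ occurs $O(Q^\eps)$ times. By \eqref{mean}, these ranges contribute
$$\ll\frac{Q^{1+\eps}}d\cdot\frac1E\cdot EH(1+T_H)^{1/2}\ll Q^\eps M.$$
Thus $\mathcal S-\mathcal S_0\ll Q^\eps(DM+Q^2/D)$. With $D=Q/(5\sqrt M)$ this is $O(Q^{2-\eta/2+\eps})$.

\subsection{The range $M\ge Q^{2+\eta}$}
As in \cite{CLMR}, we begin with the functional equation. With $\tau(\chi)$ the Gauss sum, it gives
$$\sum_ma_m\chi(m)=\frac{\tau(\chi)^3}{q^{3/2}}\sum_m\frac{\overline{\lambda_1(m)}\bar\chi(m)}{\sqrt m}\int_{(1)}\widetilde V_1(-s)\frac{L_\infty(\frac12+s,\widetilde F_1)}{L_\infty(\frac12-s,F_1)}\Big(\frac{q^3}{mM}\Big)^s\frac{ds}{2\pi i}.$$
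The terms $m>Q^{3+\eps}/M$ are negligible. In the others we move to $\Re s=0$, absorb $(q/Q)^{3s}$ into $W$, and combine $k=mn$. Then $k\le Q^{6+\eps}/M^2\le Q^{2-\eta}$, and by \eqref{RS} the coefficients of $k$ have $\ell^2$-norm $O(Q^\eps)$. It suffices to show that
$$\mathcal G(k)=\sum_qW\Big(\frac qQ\Big)q^{-3/2}\sump_{\chi\bmod q}\tau(\chi)^3\bar\chi(k)$$
has $\ell^2$-norm $O(Q^{2-\delta})$ on $k\le Q^{2-\eta}$.

We evaluate the character sum much as in \cite[Section 5]{BL}. Since $\tau(\chi)\bar\chi(k)=\sum_a\chi(a)e(ak/q)$ for all $k$, formula \eqref{mob} shows that it equals
$$\frac12\sum_\pm\sum_{dr=q}\mu(d)\phi(r)\sums_{a\bmod q}e\Big(\frac{ak}q\Big)\sums_{\substack{x,y\bmod q\\axy\equiv\pm1\ (r)}}e\Big(\frac{x+y}q\Big).$$
If a prime $p$ divides $(d,r)$, the substitution $x\mapsto x+q/p$ shows that the inner sum vanishes. Otherwise it is $\mu(d)^2S(\pm\overline{ad^2},1;r)$.

Write $\phi(r)=r\sum_{f\mid r}\mu(f)/f$, and let $\mathcal G_{d,f}$ be the part of $\mathcal G$ belonging to $d$, $f$ and one sign. It is a sum of $e(ak/q)$ over reduced fractions with $df\mid q$, with coefficients $O(Q^\eps d^{-3/2}f^{-1})$. By the large sieve, $\|\mathcal G_{d,f}\|_2\ll Q^{2+\eps}(df)^{-3/2}$. So the terms $df>D$ contribute $O(Q^{2+\eps}D^{-1/2})$.

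For $df\le D$ we sum over $a$ and obtain
$$|\mathcal G_{d,f}(k)|\le\Big|\sum_{\substack{f\mid r\\(r,d)=1}}W\Big(\frac{dr}Q\Big)r^{1/2}\,\Kl(\pm k\bar d^3;r)\Big|,$$
where we bounded the Ramanujan sum modulo $d$ by $d$. Theorem \ref{thm1}, with $Q/d$ in place of $Q$, now gives
$$\|\mathcal G\|_2\ll D^C\big(Q^{2-\eta/2+\eps}+Q^{2-\delta}\big)+Q^{2+\eps}D^{-1/2}.$$
Taking for $D$ a small power of $Q$, depending on $\eta$, proves \eqref{goal} in this range.

\subsection{The range $Q^{2-\eta}<M<Q^{2+\eta}$}\label{middle}
Here $2N\le Q^{3/2}$. Put $S_a(\xi)=\sum a_me(m\xi)$, and for a character $\psi$ of modulus dividing $q$ put
$$\hat a(\psi)=\sums_{x\bmod q}\bar\psi(x)S_a(x/q).$$
We use the same notation for $b$. For primitive $\chi$ we have $\hat a(\chi)=\tau(\bar\chi)\sum a_m\chi(m)$. Hence by \eqref{mob},
$$\mathcal S=\sum_q\frac1qW\Big(\frac qQ\Big)\sum_{dr=q}\mu(d)\sum_{\substack{\psi\bmod r\\\text{even}}}\hat a(\psi)\overline{\hat b(\psi)}.$$

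If $\psi$ has conductor $q/k$, then $d\mid k$, and by \cite[Lemma 3.1.3]{Mi},
$$\hat a(\psi)=\tau(\overline{\psi^*})\sum_{g\mid k}g\,\mu(k/g)\overline{\psi^*}(k/g)\sum_ma_{gm}\psi^*(m).$$
So \eqref{poly} gives $q^{-1}|\hat a(\psi)\hat b(\psi)|\ll Q^\eps\rho(k)^2\mathcal L(\psi,1)$. By \eqref{mean}, the terms $d>D$ contribute $\ll Q^\eps\sum_{k>D}\rho(k)^2(Q/k)^2\ll Q^{2+\eps}/D$.

For $d\le D$ we sum over $\psi$ and obtain
$$\frac{\mu(d)}{2d}\sum_\pm\sum_{t\bmod d}\sum_{d\mid q}W\Big(\frac qQ\Big)\sum_{f\mid q/d}\frac{\mu(f)}f\sums_{\substack{x\bmod q\\(x+tq/d,\,d)=1}}S_a\Big(\frac xq\Big)\overline{S_b\Big(\pm\Big(\frac xq+\frac td\Big)\Big)}.$$
The terms $f>D^2$ have total weight $O(Q^\eps D^{-2})$ for each $q$. By the Cauchy--Schwarz inequality and the large sieve, they contribute $O(Q^{2+\eta+\eps}/D)$ after summation over $d$.

For $f\le D^2$, let $\omega(x,q)$ be the indicator function of the conditions $df\mid q$ and $(x+tq/d,d)=1$. It is periodic modulo $d^2f\le D^4$ and invariant under $x\mapsto x+q$. We open $S_b$, apply the Cauchy--Schwarz inequality in $n$, and use Theorem \ref{thm2} with $Z^*\le Q^\eta$. Altogether,
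$$\mathcal S\ll Q^{2+\eta+\eps}/D+(DQ^\eta)^CQ^{2-\delta},$$
where $C$ and $\delta$ do not depend on $\eta$. We take $D=Q^{2\eta}$ and fix $\eta$ so small that $3C\eta<\delta/2$. This completes the proof of \eqref{goal}.

\subsection{The main term}
Reassembling the terms $\mathcal S_0$, we find that the moment equals
$$\frac1{\gamma_{12}(0)}\sum_qW\Big(\frac qQ\Big)\phi^+(q)\sum_{\{i,j\}=\{1,2\}}\int_{(\eps)}\gamma_{ij}(s)D_{ij}(1+2s;q)q^{3s}\frac{ds}{2\pi is}+O(Q^{2-\delta}),$$
where the inner sum runs over both orderings. A comparison of Euler factors gives
$$D_{ij}(s;q)=L(s,F_i\times\widetilde F_j)\prod_{p\mid q}L_p(s,F_i\times\widetilde F_j)^{-1}\prod_{p\nmid q}H_p(p^{-s}),$$
with
$$H_p(x)=1-\overline{\lambda_i(p)}\lambda_j(p)x^2+\big(|\lambda_i(p)|^2+|\lambda_j(p)|^2-2\big)x^3-\lambda_i(p)\overline{\lambda_j(p)}x^4+x^6.$$
For $\Re s\ge9/10$ the two products are holomorphic and $O(q^\eps)$, by \eqref{RS} and the bound for the Satake parameters. The Rankin--Selberg $L$-function grows polynomially in vertical strips and has at most a simple pole at $s=1$.

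We may therefore shift the contour to $\Re s=-1/20$. The residues at $s=0$ combine to give $\mathcal M(q)$, and the remaining integrals are $O(q^{-3/20+\eps})$. Theorem \ref{thm3} follows. \qed

\end{document}
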